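\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}

\newcommand{\M}{\mathcal M}
\newcommand{\Per}{\mathrm{Per}_\omega}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}

\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Generic Periodicity of Ground States]{A Threshold for the Generic Periodicity of One-Dimensional Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which regular rates of decay a generic interaction on $\mathbb Z$ has a periodic ground state: this happens exactly when the decay is faster than every power. For each power law, an open set of interactions shares one non-periodic ground state, defined by a recursion of Rudin-Shapiro type. The same state is the ground state of pair interactions of arbitrarily fast decay, and it survives their small finite-range perturbations.
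\end{abstract}

\maketitle

{\small\textbf{\textit{Keywords --- }} ground states, ergodic optimization, quasicrystals, autocorrelation coefficients}

\section{Introduction}

Hunt and Ott \cite{HO} and Yuan and Hunt \cite{YH} conjectured that the optimal average of a typical regular function over a chaotic system is attained on a periodic orbit (see the survey \cite{Je}). For the shift, this says that a typical one-dimensional lattice model has a periodic ground state. The setting is the following.

Let $A$ be a finite alphabet containing $0$ and $1$. Let $S$ be the shift on the space $\Sigma$ of sequences $x=x_0x_1\cdots$ over $A$, and let $\M$ be the set of invariant probability measures. A \emph{ground state} of a continuous function $f:\Sigma\to\mathbb R$ is a measure $\nu\in\M$ minimizing $\nu(f):=\int f\,d\nu$. In a lattice model, $f$ is the sum of the interaction terms whose leftmost site is $0$.

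Fix a positive non-increasing sequence $\omega$ with $\omega(0)=1$ and $\omega(n)\to0$, and put
\[
\var_nf:=\sup\{|f(x)-f(y)|: x_i=y_i \text{ for } i<n\},\qquad [f]:=\sup_{n\ge0}\frac{\var_nf}{\omega(n)}.
\]
Let $C_\omega$ be the Banach space with norm $\|f\|:=\|f\|_\infty+[f]$. Let $\Per$ be the set of $f\in C_\omega$ such that the measure on some periodic orbit is the unique ground state of every function near $f$. This set is open, and the problem is whether it is dense.

Quas and Siefken \cite{QS} proved density for super-exponential $\omega$, and Contreras \cite{Co} proved it for exponential $\omega$, which is the H\"older case. Bousch \cite{Bo} proved the analogous statement in the Walters norm. At the other extreme, the ground state of a generic continuous function has full support \cite{BJ}. As far as we know, the problem has remained open in $C_\omega$ for subexponential rates, such as power laws and stretched exponentials.

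Allouche, Choi, Denise, Erd\'elyi and Saffari \cite{ACDES} turn the recursion defining the Rudin-Shapiro pair into a linear recursion for its autocorrelation coefficients, driven by the digits of the shift. We use a pair whose autocorrelations satisfy a recursion of the same kind (Lemma \ref{auto}). Put $L_k=16^k$, $P_0=0$, $Q_0=1$ and, with $Z=z^{L_k}$,
\begin{equation}\label{rec}
\begin{cases}
P_{k+1}:=(1+Z+\cdots+Z^{15})P_k+(Z^6+Z^9)(Q_k-P_k),\\
Q_{k+1}:=(1+Z+\cdots+Z^{15})P_k+(Z^5+Z^{10})(Q_k-P_k).
\end{cases}
\end{equation}
We identify $P_k$ and $Q_k$ with their coefficient words, which are $0$-$1$ words of length $L_k$. We shall see that the measures on the periodic orbits of $P_k^\infty=P_kP_k\cdots$ converge to a measure $\mu_*\in\M$ that gives no mass to periodic sequences. Our main result is the following.

\begin{thm}\label{main}
\textup{(i)} If $\inf_{n\ge1}\omega(2n)/\omega(n)>0$, then there is $f_0\in C_\omega$ such that $\mu_*$ is the unique ground state of $f_0+g$ whenever $\|g\|<1/4$.

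\textup{(ii)} If $\omega(2n)/\omega(n)\to0$, then $\Per$ is dense in $C_\omega$.
\end{thm}

In case (i), $\omega$ is bounded below by a power of $n$. In case (ii), it decays faster than every power. Hence we obtain

\begin{cor}
Suppose that $\omega(2n)/\omega(n)$ converges. Then a generic $f\in C_\omega$ has a periodic ground state if and only if $\omega(n)=O(n^{-s})$ for every $s$.
\end{cor}

Thus generic periodicity fails for $(n+1)^{-\alpha}$, however large $\alpha$ is. It holds for $\exp(-n^\gamma)$ and for $\exp(-\log^{1+\gamma}(n+1))$, however small $\gamma>0$ is.

The construction also applies to the quasicrystal problem \cite{Mi}. Rapidly decaying interactions on $\mathbb Z$ can have Thue-Morse \cite{GMRE} or Sturmian \cite{EKM} ground states. However, G\l odkowski and Mi\k{e}kisz \cite{GM} showed that, for sufficiently fast power decay, arbitrarily small finite-range perturbations destroy the Thue-Morse, period-doubling and Sturmian states. This leaves the question whether any non-periodic ground state of a rapidly decaying interaction withstands such perturbations. The answer is yes, already for a lattice gas with a chemical potential and a pair interaction.

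\begin{thm}\label{pair}
Let $A=\{0,1\}$ and let $\eta(0),\eta(1),\ldots$ be any positive numbers. There is an absolutely summable sequence $J$, with $|J(d)|\le\eta(d)$, such that
\[
f_J(x):=\sum_{d\ge0}J(d)\,x_0x_d
\]
has the following property. For every $r$ there is $\varepsilon>0$ such that $\mu_*$ is the unique ground state of $f_J+g$ for every function $g$ of $x_0,\ldots,x_{r-1}$ with $\|g\|_\infty\le\varepsilon$.
\end{thm}

\section{Non-periodic ground states for slow decay}

The instability results of \cite{GM} come largely from unbounded fluctuations of pattern counts. The Rudin-Shapiro sequence has large fluctuations too: by \cite{ACDES}, its autocorrelations at length $2^n$ reach about $2^{0.73n}$. We chose \eqref{rec} so that one step of the recursion annihilates the difference between the short-range correlations of the two words. Rigidity of this kind is called exact regularity in \cite{BBJS}.

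The proof of Theorem \ref{main}(i) has three parts. Lemma \ref{sync} shows that the blocks $P_k,Q_k$ can be located in an arbitrary sequence. Lemma \ref{exact} shows that a perturbation of range $L_{k-1}$ can gain energy only on the sites that these blocks do not cover. We then let $f_0$ penalize those sites.

We extend invariant measures to two-sided sequences whenever this is convenient. By \eqref{rec}, we have $P_k=\sigma^k(0)$ and $Q_k=\sigma^k(1)$ for the substitution
\[
\sigma(0)=000000\,1001\,000000,\qquad \sigma(1)=00000\,100001\,00000 .
\]

\begin{lem}\label{sync}
Let $k\ge1$ and $a,b,c\in\{0,1\}$. The word $\sigma^k(c)$ can occur in $\sigma^k(ab)$ only at position $0$ or $L_k$.
\end{lem}

\begin{proof}
Let $k=1$. The two ones of $\sigma(c)$ are at distance $3$ or $5$, whereas ones in different halves of $\sigma(ab)$ are at distance at least $11$. So they are the two ones of a single half. Their midpoint is the centre of $\sigma(c)$ and also the centre of that half, which gives the claim.

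For $k>1$, apply the case $k-1$ to the first $L_{k-1}$ letters of $\sigma^k(c)$. It shows that the position is $tL_{k-1}$ for an integer $t$. Since $P_{k-1}\ne Q_{k-1}$, the word $\sigma(c)$ occurs in $\sigma(ab)$ at position $t$. Hence $t=0$ or $16$.
\end{proof}

Let $\chi_k(x)=1$ if $x$ begins with $\sigma^k(ab)$ for some $a,b\in\{0,1\}$, and let $\chi_k(x)=0$ otherwise. By Lemma \ref{sync}, the times $i$ with $\chi_k(S^ix)=1$ are at least $L_k$ apart. Therefore
\[
\psi_k:=1-\sum_{0\le i<L_k}\chi_k\circ S^i
\]
takes only the values $0$ and $1$. It depends on the first $3L_k$ letters.

\begin{lem}\label{exact}
The limit $\mu_*$ exists, gives no mass to periodic sequences, and satisfies $\mu_*(\psi_k)=0$ for all $k\ge1$. If $g$ depends only on the first $L_{k-1}$ letters, then
\begin{equation}\label{gain}
|\nu(g)-\mu_*(g)|\le(\var_0g)\,\nu(\psi_k)\qquad(\nu\in\M).
\end{equation}
\end{lem}

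\begin{proof}
For $x$ beginning with $\sigma^{k-1}(cd)$, the sum $G(cd):=\sum_{i<L_{k-1}}g(S^ix)$ depends only on $c$ and $d$. Whatever $a$ and $b$ are, the first sixteen pairs of adjacent letters of $\sigma(ab)$ consist of twelve pairs $00$, two pairs $01$ and two pairs $10$. So $\chi_k(x)=1$ implies
\[
\sum_{0\le i<L_k}g(S^ix)=12G(00)+2G(01)+2G(10)=:L_k\gamma .
\]
The number $\gamma$ is an average of values of $g$, so $|g-\gamma|\le\var_0g$.

In the two-sided space, the sets $S^i\{\chi_k=1\}$ with $0\le i<L_k$ are disjoint. The integral of $g-\gamma$ over their union is zero, and the complement of the union has measure $\nu(\psi_k)$. Thus
\begin{equation}\label{gamma}
|\nu(g)-\gamma|\le(\var_0g)\,\nu(\psi_k).
\end{equation}
For $j\ge k$, the function $\psi_k$ vanishes on the orbit of $P_j^\infty$, so the mean of $g$ on this orbit is $\gamma$. Hence $\mu_*$ exists, $\mu_*(g)=\gamma$ and $\mu_*(\psi_k)=0$. Now \eqref{gamma} is \eqref{gain}.

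Finally, if $x$ has period less than $L_k$, then $\chi_k$ vanishes on its orbit, so $\psi_k(x)=1$. Such sequences therefore have $\mu_*$-measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Let $c:=\inf\omega(2n)/\omega(n)$. For $j\ge0$, let $k_j$ be the least $k\ge1$ with $\omega(L_{k-1})\le2^{-j}$. Then $k_j$ is non-decreasing and tends to infinity. Put
\[
f_0:=\sum_{j\ge0}2^{-j}\psi_{k_j}.
\]
Only indices with $n<3L_{k_j}$ contribute to $\var_nf_0$. If such an index has $k_j\ge2$, then $n<2^{10}L_{k_j-2}$, and so
\[
\omega(n)\ge c^{10}\omega(L_{k_j-2})>c^{10}2^{-j}.
\]
If it has $k_j=1$, then $\omega(n)\ge\omega(48)2^{-j}$. Summing a geometric series gives $\var_nf_0=O(\omega(n))$, so $f_0\in C_\omega$.

Let $g\in C_\omega$. Define $g_j(x)$ by keeping the first $L_{k_j-1}$ letters of $x$, replacing the others by $0$, and evaluating $g$. Then $g_j\to g$ uniformly, $\var_0g_0\le[g]$, and
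\[
\var_0(g_j-g_{j-1})\le2\|g_j-g_{j-1}\|_\infty\le4[g]2^{-j}\qquad(j\ge1).
\]
Applying \eqref{gain} to $g_0$ and to each difference gives $|\nu(g)-\mu_*(g)|\le4[g]\nu(f_0)$. Since $\mu_*(f_0)=0$, we get
\[
\nu(f_0+g)-\mu_*(f_0+g)\ge(1-4[g])\,\nu(f_0).
\]
If $\nu(f_0)=0$, then \eqref{gain} forces $\nu=\mu_*$. This proves (i).
\end{proof}

\section{Periodic ground states for fast decay}

Contreras's proof starts from an estimate of Bressaud and Quas \cite{BQ}, which provides an orbit of period $e^{o(n)}$ whose words of length $n$ all occur in a given invariant set. This period is too long when $\omega$ is subexponential, and we replace that estimate by an entropy argument.

Lemmas \ref{sub}--\ref{returns} adapt known arguments to $C_\omega$: the Ma\~n\'e lemma (see \cite{Bo}), the perturbation by the distance to an orbit \cite{YH,Co}, and the halving of periods due to Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}. They show that, away from $\Per$, long words cannot recur quickly in a ground state. We then perturb so as to penalize entropy. This forces a word of length $n^3$ to be almost determined by its two ends of length $n$, which is incompatible with slow recurrence.

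In this section we assume $\omega(2n)/\omega(n)\to0$ and write $W(m):=\sum_{j>m}\omega(j)$. Both $\omega$ and $W$ decay faster than every power. Moreover,
\[
W(2m+1)\le2\sum_{j>m}\omega(2j)=o(W(m)).
\]
So for each $\delta>0$ there is an integer $K\ge2$ such that
\begin{equation}\label{K}
W(K(m+1))\le\delta W(m)\qquad\text{for all }m\ge0.
\end{equation}

Write $f^{(p)}:=\sum_{i<p}f\circ S^i$. If $x$ and $y$ agree in their first $p+m$ places, then
\begin{equation}\label{dist}
|f^{(p)}(x)-f^{(p)}(y)|\le[f]W(m).
\end{equation}
Given $f\in C_\omega$, let $e:=\min_{\nu\in\M}\nu(f)$. For a word $w$ of length $p\ge1$, let
\[
D(w):=f^{(p)}(w^\infty)-pe\ge0 .
\]

\begin{lem}\label{sub}
There is a function $u$ with $\var_mu\le[f]W(m)$ for all $m$, such that
\[
r:=f-e+u-u\circ S\ge0.
\]
If $x$ lies in the support of a ground state and agrees with $S^px$ in the first $m$ places, then $D(x_0\cdots x_{p-1})\le2[f]W(m)$.
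\end{lem}

\begin{proof}
Let $u(x)$ be the infimum of $f^{(|v|)}(vx)-|v|e$ over all finite words $v$, including the empty word. By \eqref{dist} and $D\ge0$, it is at least $-[f]W(0)$. The bound on $\var_mu$ also follows from \eqref{dist}. Restricting the infimum for $u(Sx)$ to words ending in $x_0$ gives $r\ge0$.

The continuous function $r$ has integral zero for a ground state, so it vanishes on the support. For $x$ as in the statement, this gives
\[
f^{(p)}(x)-pe=u(S^px)-u(x)\le[f]W(m).
\]
Since $x$ agrees with $(x_0\cdots x_{p-1})^\infty$ in $p+m$ places, \eqref{dist} finishes the proof.
\end{proof}

Let $w$ be a primitive word of length $p$, that is, not a power of a shorter word. Let $m(w)$ be the largest length of a common prefix of two distinct points in the orbit of $w^\infty$, with $m(w)=0$ if $p=1$. Note that $m(w)<p$.

\begin{lem}\label{lock}
For all $\varepsilon,M>0$ there is $c_1>0$ with the following property. If $[f]\le M$ and $D(w)\le c_1W(m(w))$ for some primitive $w$, then $\dist(f,\Per)\le2\varepsilon$.
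\end{lem}

\begin{proof}
Take $K$ from \eqref{K} with $\delta=\min(1/2,\varepsilon/(48M))$, and let $c_1:=\varepsilon/(16K)$. Let $O$ be the orbit of $w^\infty$ and $\mu_O$ its invariant measure. Write
\[
p=|w|,\qquad m=m(w),\qquad n=Kp,\qquad a=D(w)/p=\mu_O(r).
\]
Then $W(n)\le\delta W(m)$. So the mean $\theta$ of $\omega(m+1),\ldots,\omega(n)$ satisfies
\begin{equation}\label{theta}
(n-m)\theta\ge W(m)/2,\qquad a\le\varepsilon\theta/8 .
\end{equation}

Let $\lambda(x)$ be the length of the longest prefix that $x$ shares with a point of $O$. Put $\varphi(x):=\omega(\lambda(x))$, with $\varphi=0$ on $O$. If $x$ and $y$ agree in $j$ places, then $\lambda(x)$ and $\lambda(y)$ are equal or are both at least $j$. Hence $\|\varphi\|\le2$.

If $m+1<\lambda(x)<\infty$, then $\lambda(Sx)=\lambda(x)-1$, by the definition of $m$. Thus an orbit that never enters $O$ splits into finite \emph{pieces} of two kinds: single steps with $\lambda\le m$, and runs along which $\lambda$ takes the values $J,J-1,\ldots,m+1$. We claim that the sum of $r-a+\varepsilon\varphi/2$ over each piece is non-negative.

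For a single step, or a run with $J\le n$, the mean of $\varphi$ is at least $\theta$. The claim then follows from \eqref{theta} and $r\ge0$.

Suppose that a run starts at $x$ and has $J>n$. Let $z\in O$ agree with $x$ in $J$ places, and put $t=J-n$. By \eqref{dist} and Lemma \ref{sub},
\[
r^{(t)}(x)\ge r^{(t)}(z)-3MW(n)\ge ta-D(w)-3MW(n)\ge ta-\varepsilon W(m)/8 .
\]
Here we used that $r\ge0$ and that $r$ sums to $D(w)$ over $O$. By \eqref{theta}, the remaining $n-m$ steps contribute at least $3\varepsilon W(m)/16$. The claim follows.

Apply the ergodic theorem along the ends of the pieces. For every ergodic $\nu\ne\mu_O$ we obtain $\nu(r)-a+\varepsilon\nu(\varphi)/2\ge0$. By ergodic decomposition,
\begin{equation}\label{lock1}
\nu(f+\varepsilon\varphi)-\mu_O(f+\varepsilon\varphi)\ge\frac\varepsilon2\,\nu(\varphi)\qquad(\nu\in\M).
\end{equation}

Now let $g\in C_\omega$. Comparing a run with the points of $O$ that it follows, we see that the sum of $g-\mu_O(g)$ over any piece has modulus at most $[g](p+\sum\varphi)$. Each piece has $\sum\varphi\ge\omega(m+1)$. Hence, in the same way,
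\begin{equation}\label{lock2}
|\nu(g)-\mu_O(g)|\le\Big(1+\frac p{\omega(m+1)}\Big)[g]\,\nu(\varphi)\qquad(\nu\in\M).
\end{equation}
Since $\nu(\varphi)=0$ only for $\nu=\mu_O$, inequalities \eqref{lock1} and \eqref{lock2} show that $f+\varepsilon\varphi\in\Per$.
\end{proof}

\begin{lem}\label{returns}
For all $\varepsilon,M>0$ there are $c_2,\kappa>0$ with the following property. Let $[f]\le M$ and $\dist(f,\Per)>2\varepsilon$. If a word of length $m$ occurs at two positions at distance $p\ge1$ in a point of the support of a ground state of $f$, then
\[
W(m)\ge c_2p^{-\kappa}.
\]
\end{lem}

\begin{proof}
Define $\kappa$ by $2^\kappa=1+2M/c_1$. By Lemma \ref{sub}, it suffices to prove
\begin{equation}\label{poly}
D(w)\ge c_1W(0)\,|w|^{-\kappa}
\end{equation}
for all $w$. We use induction on $|w|$. Lemma \ref{lock} gives $D(w)>c_1W(m(w))$ for every primitive $w$, which settles $|w|=1$. Proper powers are covered by $D(v^j)=jD(v)$.

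Let $w$ be primitive with $|w|\ge2$, and put $m=m(w)$. After a cyclic rotation we may write $w=w_1w_2$, with $1\le|w_1|\le|w|/2$, so that $(w_1w_2)^\infty$ and $(w_2w_1)^\infty$ agree in $m$ places. These two sequences then agree with $w_1^\infty$ and $w_2^\infty$ in $|w_1|+m$ and $|w_2|+m$ places, respectively. By \eqref{dist},
\[
D(w_1)\le D(w_1)+D(w_2)\le D(w)+2MW(m)\le2^\kappa D(w).
\]
So \eqref{poly} for $w_1$ implies \eqref{poly} for $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
Suppose that $\dist(f_1,\Per)>3\varepsilon$ for some $f_1\in C_\omega$ and $\varepsilon>0$. Put $M=[f_1]+\varepsilon$, take $c_2$ and $\kappa$ from Lemma \ref{returns}, and let $s=3\kappa+2$. Let $n_0$ be a large integer and $n_{j+1}=n_j^3$. All the estimates below hold for every $j\ge0$ once $n_0$ is large enough.

Let $m_j$ be the largest $m$ with $\omega(m)\ge n_j^{-s}$. Then $m_j<n_j$ and
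\[
W(m_j)\le n_j^{1-s}+W(n_j)\le2n_j^{-3\kappa-1}<c_2n_{j+1}^{-\kappa}.
\]
So Lemma \ref{returns} gives the following.
\begin{enumerate}
\item[$(*)$] If $\|f-f_1\|\le\varepsilon$ and $\mu$ is a ground state of $f$, then no word of length $m_j$ occurs twice in a word of length $n_{j+1}$ of positive $\mu$-measure.
\end{enumerate}

\medskip
\noindent\emph{Step 1: the perturbation.}
We subtract a strongly convex function from the energy and linearize at a minimizer. This is a standard device from variational principles; convexity is also central to the study of typical periodicity in \cite{GSZ}. Using entropy keeps the loss logarithmic in the number of words.

For $\nu\in\M$, let $\nu_j$ be the vector of the measures of the $R_j:=|A|^{m_j+1}$ words of length $m_j+1$. For probability vectors $q$ indexed by these words, put
\[
\Psi_j(q):=\sum_w(q_w+R_j^{-1})\log(q_w+R_j^{-1}).
\]
This function and its first partial derivatives are $O(n_j)$. By the Cauchy-Schwarz inequality, its Hessian form satisfies $\sum_wh_w^2/(q_w+R_j^{-1})\ge|h|_1^2/2$. Hence
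\begin{equation}\label{convex}
\Psi_j(q')\ge\Psi_j(q)+\langle\nabla\Psi_j(q),q'-q\rangle+\tfrac14|q'-q|_1^2 .
\end{equation}

Let $\tau_j:=n_j^{-s-2}$, and let $\mu$ minimize the continuous function
\[
\nu\mapsto\nu(f_1)-\sum_j\tau_j\Psi_j(\nu_j)
\]
on the compact set $\M$. Let $g_j(x)$ be $-\tau_j$ times the coordinate of $\nabla\Psi_j(\mu_j)$ indexed by $x_0\cdots x_{m_j}$. Then
\[
\|g_j\|\le3\|g_j\|_\infty/\omega(m_j)=O(1/n_j).
\]
So $f:=f_1+\sum_jg_j$ satisfies $\|f-f_1\|\le\varepsilon$. By minimality and \eqref{convex},
\begin{equation}\label{growth}
\nu(f)-\mu(f)\ge\frac14\sum_j\tau_j|\nu_j-\mu_j|_1^2\qquad(\nu\in\M).
\end{equation}
In particular, $\mu$ is a ground state of $f$, and $(*)$ applies to it.

\medskip
\noindent\emph{Step 2: the ends of a word almost determine it.}
Fix $j$ and write $m=m_j$, $n=n_j$, $N=n^3$ and $t=N-n$. Let $U$ be a random word of length $N$ distributed according to $\mu$. Let $B$ be the pair formed by its first $n$ and last $n$ letters. Let $V$ be a conditionally independent copy of $U$ given $B$, and let $\pi:=\mathbb P(U\ne V)$. We show that $\pi\le1/N$.

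Let $c(U)$ be the vector counting the words of length $m+1$ that start at the positions $0,\ldots,t-1$ of $U$. Almost surely, $U\ne V$ implies $c(U)\ne c(V)$. Indeed, let $i$ be the first position where they differ, so that $n\le i<t$. By $(*)$, the word $V_{i-m}\cdots V_{i-1}$ occurs in $U$ only at position $i-m$. So $V_{i-m}\cdots V_i$ does not occur in $U$, although it is counted in $c(V)$.

For a non-zero integer vector $b$, the mean of $|\langle\xi,b\rangle|$ over all sign vectors $\xi$ is at least $1$. We can therefore fix a sign vector $\xi$ with
\[
\E|\langle\xi,c(U)-c(V)\rangle|\ge\pi .
\]
Rename the pair $U,V$ as $U^+,U^-$ so that $\langle\xi,c(U^+)\rangle\ge\langle\xi,c(U^-)\rangle$, taking $U^+=U$ in case of a tie. Both words have ends $B$, the average of their laws is the law of $U$, and
\begin{equation}\label{bias}
\E\langle\xi,c(U^+)\rangle-\E\langle\xi,c(U)\rangle\ge\pi/2 .
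\end{equation}

The first $n$ and the last $n$ letters of $U^+$ have the same law. So there is a stationary Markov chain of copies of $U^+$, in which each copy is conditioned to begin with the last $n$ letters of its predecessor. Place these copies at the positions $0,t,2t,\ldots$. The resulting law on $\Sigma$ is $S^t$-invariant, and averaging over $t$ shifts gives $\nu^+\in\M$. Define $\nu^-$ from $U^-$ in the same way.

The $\nu^\pm$-measure of a word of length at most $n$ is $1/t$ times its expected number of occurrences at the positions $0,\ldots,t-1$ of $U^\pm$. Hence $(\nu^++\nu^-)/2$ agrees with $\mu$ on words of length $n$, and
\[
\big(\nu^+(f)-\mu(f)\big)+\big(\nu^-(f)-\mu(f)\big)\le2M\omega(n).
\]
Both terms on the left are non-negative. Also, \eqref{bias} gives $|\nu_j^+-\mu_j|_1\ge\pi/(2t)$. So \eqref{growth} yields
\[
\pi^2\le32MN^2n^{s+2}\omega(n)\le N^{-2},
\]
because $\omega$ decays faster than every power.

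\medskip
\noindent\emph{Step 3: the contradiction.}
Let $H_j$ be the Shannon entropy of $\mu$ on words of length $n_j$. By conditional independence and Fano's inequality,
\[
H(U\mid B)=H(U\mid B,V)\le H(U\mid V)\le\log2+\pi N\log|A|\le\log(2|A|).
\]
Since $H(B)\le2H_j$, we get $H_{j+1}\le2H_j+\log(2|A|)$. Thus $H_j=O(2^j)$.

On the other hand, $(*)$ shows that the occurrences of a given word of length $n_j$ at the positions $0,\ldots,n_j-1$ are almost surely disjoint events. Every such word therefore has measure at most $1/n_j$, and
\[
H_j\ge\log n_j=3^j\log n_0.
\]
For large $j$ these two bounds conflict, which proves (ii).
\end{proof}

\section{Application to pair interactions}

Let $A=\{0,1\}$. The energy of a pair interaction is a linear combination of the autocorrelation coefficients
\[
a_\nu(d):=\int x_0x_d\,d\nu\qquad(d\ge0).
\]
The lower bound in \cite{ACDES} follows the autocorrelation recursion along shifts with periodic digits, where it repeats a single matrix. The shifts below are similar, repeating the hexadecimal digit $5$.

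Put $\M_0:=\M$ and $\M_k:=\{\nu\in\M:\nu(\psi_k)=0\}$ for $k\ge1$. Thus $\M_k$ consists of the invariant measures carried by two-sided concatenations of $P_k$ and $Q_k$. By Lemma \ref{exact}, $\bigcap_k\M_k=\{\mu_*\}$.

For $\nu\in\M_1$, condition on $\chi_1=1$ and write $x=\sigma(y)$. The law $\nu'$ of $y$ is invariant. Since the decomposition into blocks is unique by Lemma \ref{sync}, we have $\nu\in\M_{k+1}$ if and only if $\nu'\in\M_k$. For $\nu\in\M_k$, let $\nu^{(k)}$ be the result of applying this operation $k$ times.

\begin{lem}\label{auto}
Let $t_k(d):=L_kd+\frac13(L_k-1)$. For $\nu\in\M_k$ and $d\ge0$, we have
\[
a_\nu(t_k(d))=L_k^{-1}a_{\nu^{(k)}}(d).
\]
\end{lem}

\begin{proof}
The ones of $\sigma(y)$ lie in the classes $5,6,9,10$ modulo $16$. Two of them at distance $16d+5$ must be at positions $16i+5$ and $16(i+d)+10$. These positions both carry a one exactly when $y_i=y_{i+d}=1$. So $a_\nu(16d+5)=a_{\nu'}(d)/16$ for $\nu\in\M_1$. Now iterate, using $t_{k+1}(d)=16t_k(d)+5$.
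\end{proof}

Let $F:=\{1,2,4,6,7,8,9,10,14,18\}$ and
\[
E_k(\nu):=-a_\nu(t_k(0))+2\sum_{d\in F}a_\nu(t_k(d)).
\]

\begin{lem}\label{pack}
For $k\ge0$, the set of minimizers of $E_k$ on $\M_k$ is $\M_{k+1}$.
\end{lem}

\begin{proof}
By Lemma \ref{auto}, it suffices to treat $k=0$. Call the ones particles, and call a sequence admissible if no two particles are at a distance in $F$. In $\sigma(y)$, the distances below $27$ lie in
\[
\{3,5\}\cup\big(16+\{0,\pm1,\pm3,\pm4,\pm5\}\big).
\]
So $\sigma(y)$ is admissible, and $E_0=-1/8$ on $\M_1$.

In an admissible sequence, each gap between consecutive particles is $3$, $5$ or at least $11$. Two short gaps cannot be adjacent, since $6,8,10\in F$. The particles thus form singletons and pairs, separated by gaps of at least $11$.

The distance $h$ between the midpoints of two neighbouring pairs is an integer, and we claim that $h\ge16$.
\begin{enumerate}
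\item[$\bullet$] If the pairs have lengths $5$ and $5$, this is immediate.
\item[$\bullet$] For lengths $3$ and $5$ we have $h\ge15$, and $h=15$ produces the distance $14$.
\item[$\bullet$] For lengths $3$ and $3$ we have $h\ge14$. The values $h=14$ and $h=15$ produce the distances $14$ and $18$, respectively.
\end{enumerate}
Hence the open intervals of length $16$ centred at the pairs, and those of length $9$ centred at the singletons, are disjoint. An invariant measure on admissible sequences therefore has density at most $1/8$. Equality requires that, almost surely, there are no singletons and the intervals tile the line. This means that the measure lies in $\M_1$.

For arbitrary $\nu$, let $v:=\sum_{d\in F}a_\nu(d)$. Delete every particle that has another particle to its right at a distance in $F$. This leaves an invariant measure on admissible sequences, of density at least $a_\nu(0)-v$. So $a_\nu(0)\le1/8+v$ and $E_0(\nu)\ge-1/8+v$. If $E_0(\nu)=-1/8$, then $v=0$ and $a_\nu(0)=1/8$, so $\nu\in\M_1$.
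\end{proof}

\begin{lem}\label{lp}
Let $\alpha$ and $\beta$ be functions of finitely many letters. Suppose that $\nu(\alpha)\ge0$ on $\M$, and that $\nu(\beta)\ge0$ whenever $\nu(\alpha)=0$. Then there is $C>0$ with $\nu(\beta)\ge-C\nu(\alpha)$ on $\M$.
\end{lem}

\begin{proof}
The distributions of the first $r$ letters under invariant measures form a polytope. Indeed, by Markov extension they are exactly the probability vectors whose two marginals on $r-1$ consecutive letters agree. Take $r$ large enough for $\alpha$ and $\beta$, and choose $C$ so that the inequality holds at every vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
We choose $\theta_0,\theta_1,\ldots>0$ successively so that
\[
\Delta_k(\nu):=\sum_{j\le k}\theta_j\big(E_j(\nu)-E_j(\mu_*)\big)
\]
is non-negative on $\M$ and vanishes exactly on $\M_{k+1}$. For $k=0$, this holds for any $\theta_0>0$ by Lemma \ref{pack}.

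Let $k\ge1$. Lemmas \ref{pack} and \ref{lp} give $E_k(\nu)-E_k(\mu_*)\ge-C_k\Delta_{k-1}(\nu)$. So for every sufficiently small $\theta_k>0$,
\begin{equation}\label{step}
\Delta_k\ge(1-2^{-k-1})\Delta_{k-1}\ge0 .
\end{equation}
If $\Delta_k(\nu)=0$, then $\nu\in\M_k$ and $E_k(\nu)=E_k(\mu_*)$, so $\nu\in\M_{k+1}$. Conversely, every term of $\Delta_k$ vanishes on $\M_{k+1}$.

The numbers $t_k(d)$, with $k\ge0$ and $d\in F\cup\{0\}$, are distinct, because no such $d$ is congruent to $5$ modulo $16$. Set $J(t_k(0))=-\theta_k$ and $J(t_k(d))=2\theta_k$ for $d\in F$, and set $J=0$ elsewhere. By taking each $\theta_k$ small enough when it is chosen, we ensure that $|J|\le\eta$ and $\sum|J(d)|<\infty$. By \eqref{step},
\[
\Delta(\nu):=\nu(f_J)-\mu_*(f_J)=\lim_{j\to\infty}\Delta_j(\nu)\ge\tfrac12\Delta_k(\nu)\qquad\text{for all }k .
\]
In particular, $\Delta(\nu)>0$ unless $\nu=\mu_*$.

Given $r$, choose $k\ge1$ with $L_{k-1}\ge r$. Lemma \ref{lp} with $\beta=-\psi_k$ gives $\nu(\psi_k)\le C\Delta_{k-1}(\nu)\le2C\Delta(\nu)$. By \eqref{gain}, every function $g$ of the first $r$ letters satisfies
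\[
|\nu(g)-\mu_*(g)|\le4C\|g\|_\infty\Delta(\nu).
\]
The theorem follows with $\varepsilon=1/(8C)$.
\end{proof}

\section{Concluding remark}

The function $f_0$ of Theorem \ref{main}(i) contains many-body terms, and its stability is uniform in the range of the perturbation. In Theorem \ref{pair} the interaction is two-body, but $\varepsilon$ depends on the range. Some such restriction is necessary: if $f_J\in C_\omega$ with $\omega$ as in Theorem \ref{main}(ii), then arbitrarily small perturbations in $C_\omega$ make the ground state periodic. We have not treated irregular rates, for which $\omega(2n)/\omega(n)$ has lower limit zero and positive upper limit, and we make no claim about positive temperature.

\end{document}
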